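\documentclass[12pt]{article}
\usepackage[a4paper,hmargin=2.2cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\eps{\varepsilon}
\newcommand\db{\bar\partial}
\newcommand\Ca{\mathcal C}
\newcommand\cu{\mathsf c}
\newcommand\mean[1]{\langle #1\rangle}
\newcommand\col[1]{\|#1\|_{\mathrm{col}}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\begin{document}
\title{Small deficiencies of entire functions and their threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1959 Edrei and Fuchs proved that an entire function of finite order whose deficiencies have sum close to $2$ has some large deficiencies, close to multiples of $1/q$, where $q$ is the integer nearest to the order. Whether small deficiencies can occur next to the large ones is Problem 1.5 of Hayman's collection. We solve this problem and find the threshold up to a constant factor. For every large $q$ we construct, by gluing along nested windows, an entire function of order $q$ with infinitely many deficient values and deficiency sum at least $2-C/(q\sqrt{\log q})$. Conversely, if the sum exceeds $2-c/(q\sqrt{\log(q+1)})$, then there are at most $q$ finite deficient values and none of them has a small deficiency.
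\end{abstract}

\section{Introduction}
Let $f$ be a transcendental entire function. For $a\in\C$ put
$$
T(r,f)=m(r,f)=\frac1{2\pi}\int_0^{2\pi}\log^+|f(re^{i\theta})|\,d\theta,\qquad m(r,a)=m\Big(r,\frac1{f-a}\Big).
$$
The \underline{order} and the \underline{lower order} of $f$ are the upper and the lower limit of $\log T(r,f)/\log r$ as $r\to\infty$. The \underline{deficiency} of $a$ is
$$
\delta(a,f)=\liminf_{r\to\infty}\frac{m(r,a)}{T(r,f)},
$$
and $a$ is \underline{deficient} if $\delta(a,f)>0$. Since $\delta(\infty,f)=1$, Nevanlinna's defect relation reads
$$
\Sigma(f):=1+\sum_{a\in\C}\delta(a,f)\le2 .
$$
For functions of finite order the case of equality is rigid.

\begin{thm}[Pfluger 1946, \cite{Pf}]
If $f$ has finite order and $\Sigma(f)=2$, then the order is a positive integer $q$ and every deficiency is a multiple of $1/q$. In particular there are at most $q$ finite deficient values.
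\end{thm}

Edrei and Fuchs \cite{EF1,EF2} proved a stable version. If $\Sigma(f)>2-\eps(\lambda)$, where $\eps(\lambda)>0$ depends on the lower order $\lambda$, then the order is close to an integer $q$, and there are ``large'' deficiencies, close to positive multiples of $1/q$, whose sum is almost $2$. Their theorem says nothing about the remainder of the sum.

\begin{quest}[Edrei and Fuchs; {\cite[Problem 1.5]{HL}}]\label{q:EF}
In this situation, can there also be a finite or infinite number of small deficiencies?
\end{quest}

If nothing is assumed about $\Sigma(f)$, there can be infinitely many deficient values for every order greater than $1/2$. This is due to Arakelyan \cite{Ar}, and Eremenko \cite{Er92} later gave a self-similar construction. On Question \ref{q:EF} itself the 2018 update \cite{HL} records no progress, and adds that Hayman expected a negative answer. Eremenko \cite[Problem 2]{Er08} reduced it to a question on level sets of subharmonic functions. We know of no later work on either question.

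The question can be read in two ways.
\begin{enumerate}[label=(\roman*),leftmargin=0.9cm]
\item Fix the lower order. Are small deficiencies excluded once $\Sigma(f)$ is close enough to $2$?
\item Let $q$ vary. The large deficiencies come in units of $1/q$. Are small deficiencies excluded once $2-\Sigma(f)$ is a small enough fixed fraction of this unit?
\end{enumerate}
We show that they are excluded in the first sense and not in the second, and we locate the transition.

\begin{thm}\label{thm:exist}
There are absolute constants $C$ and $q_0$ with the following property. For every integer $q\ge q_0$ and every sequence $(a_k)$ of distinct non-zero complex numbers there is an entire function $f$ of order and lower order $q$ such that
$$
\delta(0,f)\ge1-\frac{C}{q\sqrt{\log q}}\qquad\text{and}\qquad\delta(a_k,f)>0\quad\text{for every }k.
$$
\end{thm}

\begin{thm}\label{thm:rigid}
For every $\eps\in(0,1)$ there is $c(\eps)>0$ with the following property. Let $q\ge1$ be an integer, and let $f$ be an entire function whose lower order $\lambda$ satisfies $|\lambda-q|\le\frac12$. If
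$$
\Sigma(f)>2-\frac{c(\eps)}{q\sqrt{\log(q+1)}},
$$
then to the finite deficient values $a$ of $f$ there correspond positive integers $p(a)$ with
$$
\sum_ap(a)=q\qquad\text{and}\qquad\Big|\delta(a,f)-\frac{p(a)}q\Big|\le\eps\,\frac{p(a)}q .
$$
Thus $f$ has at most $q$ finite deficient values, and each has deficiency at least $(1-\eps)/q$.
\end{thm}

Functions of lower order less than $1/2$ have no finite deficient values, so Theorem \ref{thm:rigid} answers Question \ref{q:EF} in all cases. Let $\eps_q$ be the infimum of $2-\Sigma(f)$ over entire functions with $|\lambda-q|\le\frac12$ and infinitely many deficient values. For large $q$ the two theorems give
$$
\frac c{q\sqrt{\log q}}\le\eps_q\le\frac C{q\sqrt{\log q}} .
$$
Our constants are far apart, which leaves the following.
\begin{quest}
Does $q\sqrt{\log q}\;\eps_q$ have a limit as $q\to\infty$?
\end{quest}

\subsection{Notation}
We write $\zeta=x+iy$, and $dA$ for area. Squares are closed, with sides parallel to the axes. For a square $Q$ and $s>0$, the square $sQ$ has the same centre and is $s$ times larger. We put $S=[-1,1]^2$, and $T_Q$ is the map $\zeta\mapsto s\zeta+c$, $s>0$, which takes $Q$ onto $S$. The \underline{shadow} of a set is its projection to the real axis. We use
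$$
\col{g}=\sup_x\int_\R|g(x+iy)|\,dy,\qquad\mean u(x)=\frac1{2\pi}\int_{-\pi}^\pi u(x+iy)\,dy ,
$$
the latter for functions of period $2\pi i$. For a finite measure $\nu$ of total variation $\|\nu\|$,
$$
\Ca\nu(z)=\int\frac{d\nu(w)}{z-w},\qquad\Ca_s\nu(z)=\int_{|w-z|>s}\frac{d\nu(w)}{z-w},\qquad\Ca_*\nu=\sup_{s>0}|\Ca_s\nu| ,
$$
and $U^\nu(z)=\int\log|z-w|\,d\nu(w)$. We fix a smooth radial probability density $\varphi_1$ supported in the unit disc, and put $\varphi_s=s^{-2}\varphi_1(\cdot/s)$. The letter $C$ and the symbols $\lesssim$, $O(\cdot)$ refer to absolute constants, unless we say otherwise.

\subsection{Acknowledgment of earlier ideas}
Theorem \ref{thm:exist} rests on the method of Gl\"ucksam \cite{Gl}, which builds on \cite{BGLS}. One constructs a subharmonic function with windows surrounded by corridors, places smaller copies inside the windows, and uses the result as a weight in H\"ormander's theorem to glue prescribed holomorphic functions. Section \ref{sec:ca} adapts Lemmas 2.1--2.3 of \cite{Gl}. The use of a self-similar subharmonic function to produce infinitely many deficient values is due to Eremenko \cite{Er92}.

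The new task is to open windows on every circle while adding very little Riesz mass. For this we use a four-corner Cantor set, which has a full shadow and, by Garnett \cite{Ga}, zero analytic capacity. Eremenko and Zhang \cite{EZ} recently used these two properties, in a different way, to disprove a conjecture of Fuchs on logarithmic derivatives. The square root of a logarithm is familiar from the work of Mateu, Tolsa and Verdera \cite{MTV} on such sets, and of Anderson and Eiderman \cite{AE} on Cauchy transforms of point masses. Here we need a large Cauchy transform on \emph{every} vertical line, and we obtain it from Melnikov's identity \cite{Me} and a stopping rule.

Theorem \ref{thm:rigid} involves no gluing. It is deduced from known weak type estimates for the Cauchy transform, by a stopping argument of a kind that is standard in the theory of rectifiability.

\section{Preliminary Lemmas}
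\subsection{Complex analysis lemmas}\label{sec:ca}
\begin{defn}
Let $u$ be continuous and subharmonic. A square $Q$ is a \underline{window} of $u$, of height $t>0$, if $u=0$ on $2Q$ and $u\ge t$ on $4Q\setminus3Q$. A square $I$ is an \underline{island} of $u$ if $u<0$ on $I$ and $u>0$ on the closure of $4I\setminus3I$. A function $V$ on $4S$ is \underline{admissible} if it is continuous, subharmonic in the interior, $|V|\le1$, and $V\ge0$ outside $\frac95S$.
\end{defn}

\begin{lem}\label{lem:window}
\begin{enumerate}[label=($W_\arabic*$),leftmargin=1.2cm]
\item Suppose that the squares $4Q_1,\dots,4Q_n$ are disjoint and lie in the interior of a square $P$. Then there is a continuous $v:P\to[0,1]$, subharmonic in the interior, for which all the $Q_j$ are windows.
\item Let $Q$ be a window of $u$ of height $t$, and let $V$ be admissible. Then the function equal to $tV\circ T_Q$ on $2Q$, to $\max\{u,tV\circ T_Q\}$ on $4Q\setminus2Q$, and to $u$ elsewhere, is continuous and subharmonic. We say that it is obtained by \underline{inserting} $V$ into $Q$.
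\end{enumerate}
\end{lem}
\begin{proof}
For $(W_1)$ take the harmonic measure of $\partial P$ in the connected set $P\setminus\bigcup2Q_j$, extended by zero. In $(W_2)$ the new function equals $u$ on $4Q\setminus3Q$. It equals $\max\{u,tV\circ T_Q\}$ on both sides of $\partial(2Q)$, because $V\ge0$ near $\partial(2S)$.
\end{proof}

Repeating the insertion at all scales gives infinitely many families of islands.

\begin{lem}\label{lem:nested}
There are an admissible function $V$ and finite families $\mathcal I_1,\mathcal I_2,\dots$ of islands of $V$ such that:
\begin{enumerate}[label=($N_\arabic*$),leftmargin=1.2cm]
\item The squares $4I$, $I\in\bigcup_k\mathcal I_k$, are pairwise disjoint and lie in $2S$.
\item For every $k$, the shadows of the squares of $\mathcal I_k$ cover $[-1,1]$.
\end{enumerate}
\end{lem}
\begin{proof}
Divide $S$ into $50\times50$ equal squares. In column $j$, $0\le j<50$, call the square in row $5(j\bmod5)$ lower, and the square in row $25+5(j\bmod5)$ upper. The dilates $4Q$ of these $100$ squares are disjoint and lie in $\frac{53}{50}S$. By $(W_1)$ they are windows, of some common height $\omega\in(0,\frac12)$, of a function $v:4S\to[0,1]$. The function $v_*(\zeta)=(|\zeta|^2-3)/29$ is admissible and negative on $S$.

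Given an admissible $V$, start from $v$, insert $v_*$ into the lower squares, and insert $V$ into the upper squares. The result is admissible. This operation contracts the uniform distance by the factor $\omega$, so it has a fixed point $V$. The lower squares are islands of $V$, and they form $\mathcal I_1$. On $2Q$, for $Q$ upper, we have $V=\omega V\circ T_Q$. So we may take $\mathcal I_{k+1}=\{T_Q^{-1}I:\ Q\text{ upper},\ I\in\mathcal I_k\}$. Both properties follow by induction.
\end{proof}

The next lemma turns islands into deficient values. We use H\"ormander's theorem \cite[Theorem 4.2.1]{Ho}: if $U$ is subharmonic in $\C$ and the right side below is finite, then $\db\alpha=g$ has a solution with
\begin{equation}\label{eq:Ho}
\int|\alpha|^2e^{-2U}(1+|z|^2)^{-2}\,dA\le\frac12\int|g|^2e^{-2U}\,dA .
\end{equation}

\begin{lem}\label{lem:glue}
Let $q>0$, and let $u$ be continuous and subharmonic in $\C$, with $u(\zeta+2\pi i)=u(\zeta)$ and $u(\zeta+1)=e^qu(\zeta)$. For $k\ge1$ let $\mathcal I_k$ be a family of islands of $u$ which is invariant under translation by $1$, is finite modulo this translation, and whose shadows cover $\R$. Assume that all the squares $4I$ are disjoint and lie in $\{|y|<1\}$, and let $E$ be their union. Then for every sequence $(a_k)$ in $\C$ there is an entire function $f$ such that, as $x\to+\infty$, uniformly for $|y|\le\pi$:
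\begin{enumerate}[label=($E_\arabic*$),leftmargin=1.2cm]
\item $\log^+|f(e^\zeta)|\le u^+(\zeta)+o(e^{qx})$.
\item For every fixed $d>0$, $\log|f(e^\zeta)|\le u(\zeta)+o(e^{qx})$ whenever $\operatorname{dist}(\zeta,E)\ge d$.
\item For every $k$, $\liminf_{r\to\infty}m(r,a_k)/r^q>0$.
\end{enumerate}
\end{lem}
\begin{proof}
Constants in this proof may depend on all the data. Put $U(e^\zeta)=u(\zeta)$ and $U(0)=0$. This function is continuous, and it is subharmonic in $\C$ because the singularity at $0$ is removable. Since $e^{-qx}u$ is doubly periodic, it is uniformly continuous, and therefore
\begin{equation}\label{eq:uc}
\max_{|w-z|\le1}U(w)=U(z)+o(|z|^q).
\end{equation}
By periodicity there are $c_k>0$ such that for $I\in\mathcal I_k$ we have $u\le-c_ke^{qx}$ on $I$, and $u\ge c_ke^{qx}$ on $4I\setminus3I$.

Fix a smooth $\chi:\C\to[0,1]$ which equals $1$ on $3S$ and is supported in the interior of $4S$. Define $\chi_I(e^\zeta)=\chi(T_I\zeta)$ for $|y|\le\pi$, and $\chi_I(0)=0$. By conformal invariance $\int|\db\chi_I|^2dA$ does not depend on $I$. Let $\mathcal I_k'$ consist of those $I\in\mathcal I_k$ with $4I\subset\{x>x_k\}$, where $x_k\ge k+\log^+|a_k|$ is so large that
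$$
\sum_{I\in\mathcal I_k'}|a_k|^2\int|\db\chi_I|^2e^{-2U}\,dA\le2^{-k}.
$$
The sum $\Phi=\sum_k\sum_{I\in\mathcal I_k'}a_k\chi_I$ is locally finite, its terms have disjoint supports, and $|\Phi(z)|\le|z|$. Solve $\db\alpha=\db\Phi$ with the bound \eqref{eq:Ho}. Then $f=\Phi-\alpha$ is entire, and by \eqref{eq:uc}
$$
\Big(\int_{|w-z|<1}|\alpha|^2\,dA\Big)^{1/2}\le\exp\big(U(z)+o(|z|^q)\big).
$$
The mean value inequality for $|f|^2$ now gives $(E_1)$. If $\Phi$ equals a constant $a$ on the disc $|w-z|<1$, then the same inequality for $|f-a|^2$ gives $\log|f(z)-a|\le U(z)+o(|z|^q)$. With $a=0$ this is $(E_2)$.

With $a=a_k$ it shows that $\log|f(e^\zeta)-a_k|\le-\frac12c_ke^{qx}$ for $\zeta\in I\in\mathcal I_k$ and $x$ large. Every vertical line meets such an island in a segment whose length is bounded below in terms of $k$. This proves $(E_3)$.
\end{proof}

\subsection{Lemmas on Cauchy transforms of measures}
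Let $\cu(z,w,w')$ be the reciprocal of the radius of the circle through $z,w,w'$, with $\cu=0$ for collinear points. Melnikov's identity \cite{Me} says that for distinct points
$$
\cu(z_1,z_2,z_3)^2=\sum_{\pi\in S_3}\frac1{(z_{\pi(2)}-z_{\pi(1)})\overline{(z_{\pi(3)}-z_{\pi(1)})}} .
$$
Let $\sigma$ be a positive measure with compact support and bounded density. Each of the six terms is then absolutely integrable in two of its variables, and so for every $z$
\begin{equation}\label{eq:Mel}
\iint\cu(z,w,w')^2\,d\sigma(w)\,d\sigma(w')=2|\Ca\sigma(z)|^2-4\Re\,\Ca\big(\overline{\Ca\sigma}\cdot\sigma\big)(z).
\end{equation}
This identity gives the basic block of our construction.

\begin{lem}\label{lem:block}
For every $L\ge1$ there is a smooth function $\psi_L$, supported in $[-50,50]^2$, such that:
\begin{enumerate}[label=($P_\arabic*$),leftmargin=1.2cm]
\item $\col{\db\psi_L}\lesssim1/L$.
\item $|\nabla^n\psi_L|\le e^{CL^2}$ for $n=1,2,3$.
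\item Every vertical line over $[0,1]$ contains a point where $|1+\psi_L|\le1/\sqrt2$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $L$ is larger than any given absolute constant.

\underline{The Cantor set.} Divide a square of side $\ell$ into $4\times4$ cells. Its children are the cells whose (column, row) is $(0,1)$, $(1,3)$, $(2,0)$ or $(3,2)$. Their shadows tile the shadow of the parent, and they are at distance at least $\ell/4$ from each other. Starting from $[0,1]^2$ we get squares of generation $k$, of side $4^{-k}$, at mutual distance at least $4^{-k}$.

Let $z,w,w'$ lie in the children $(0,1)$, $(1,3)$, $(2,0)$ respectively. In units of $\ell/4$ we have $w-z\in[0,2]\times[1,3]$ and $w'-z\in[1,3]\times[-2,0]$. The determinant of these vectors is at most $-1$, and hence
\begin{equation}\label{eq:noncol}
\cu(z,w,w')\gtrsim1/\ell .
\end{equation}
A quarter turn permutes the children cyclically. So for every child there are two other children for which \eqref{eq:noncol} holds.

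\underline{The stopping rule.} For a square $Q$ of side $\ell$, let $\sigma_Q$ be the uniform measure of mass $\ell$ on $Q$. Note that $|\Ca\sigma_Q|\lesssim1$ everywhere. Put $N=\lceil KL^2\rceil$, where the absolute constant $K$ is chosen below. At step $0$ the square $[0,1]^2$ is active. At step $k$ let $\sigma_k$ be the sum of $\sigma_Q$ over all stopped and all active squares. If $k<N$, we stop each active square on which $|\Ca\sigma_k|\ge L$ somewhere, and replace every other active square by its four children, which become active.

Each $\sigma_k$ projects to Lebesgue measure on $[0,1]$. So a disc of radius $r$ has mass at most $2r$, and
$$
\int_{|w-z|\ge r}|w-z|^{-2}\,d\sigma_k(w)\lesssim1/r .
$$
Let $Q$ be active at step $k$ and let $z\in Q$. The rest of $\sigma_k$ is at distance at least $4^{-k}$ from $Q$, so $\Ca\sigma_k$ has oscillation $O(1)$ on $Q$. Subdividing a square $Q'$ of generation $j\ge k$ which is not contained in $Q$ changes the transform at $z$ by $O\big(4^{-j}\int|w-z|^{-2}d\sigma_{Q'}(w)\big)$. All such subdivisions of generation $j$ together change it by $O(4^{k-j})$. Consequently:
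\begin{itemize}
\item if $Q$ is subdivided, then $\Ca\sigma_{k+1}=\Ca\sigma_k+O(1)$ on $Q$;
\item if $Q$ is stopped, then $\Ca\sigma_N=\Ca\sigma_k+O(1)$ on $Q$.
\end{itemize}
Put $\sigma=\sigma_N$. The square $[0,1]^2$ is not stopped, and the parent of any later square was not stopped. Hence $|\Ca\sigma|\le L+O(1)\le2L$ on the support of $\sigma$, while $|\Ca\sigma|\ge L-O(1)\ge L/2$ on every stopped square.

Now let $z$ lie in a square which is active at step $N$. Its $N$ ancestors were all subdivided. By \eqref{eq:noncol}, each of them contributes at least an absolute constant to the left side of \eqref{eq:Mel}, and these contributions come from disjoint sets of pairs $(w,w')$. We choose $K$ so that the left side is at least $12L^2$. Then $|\Ca(\overline{\Ca\sigma}\cdot\sigma)(z)|\ge L^2$.

Define $\nu_1=\sigma$ and $\nu_2=L^{-1}\overline{\Ca\sigma}\cdot\sigma$. We have shown that $|\nu_s|\le2\sigma$, and that every vertical line over $[0,1]$ contains a point of $[0,1]^2$ where $|\Ca\nu_1|\ge L/2$ or $|\Ca\nu_2|\ge L/2$.

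\underline{The function $\psi_L$.} Let $\chi$ be a fixed cut-off function, equal to $1$ on $[-1,2]^2$ and supported in $[-2,3]^2$. Put $\phi_s=\chi\cdot(\Ca\nu_s*\varphi_{4^{-N}})$. The density of $\nu_s$ is at most $2\cdot4^N$, and the convolution changes the kernel $1/z$ only for $|z|<4^{-N}$. So it changes $\Ca\nu_s$ by $O(1)$.

We have $\col{\db\phi_s}\lesssim1$, because the projection of $|\nu_s|$ has density at most $2$ and the convolved transform is $O(1)$ where $\nabla\chi\ne0$. The derivatives of $\phi_s$ of order at most $3$ are $O(4^{4N})$. By the intermediate value theorem, every vertical line over $[0,1]$ contains a point where $|\phi_1|=L/4$ or $|\phi_2|=L/4$. Set
$$
\psi_L(\zeta)=\frac{2\sqrt2}L\sum_{s=1}^2\sum_{j=0}^3i^{\,j}\,\phi_s\big(\zeta-6i(4s-4+j)\big).
$$
The eight terms have disjoint supports, and $(P_1)$, $(P_2)$ are clear. On every vertical line over $[0,1]$ one of the terms takes a value of modulus $1/\sqrt2$ whose argument is within $\pi/4$ of $\pi$. At that point $|1+\psi_L|^2\le1+\frac12-1$.
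\end{proof}

The rest of this subsection is needed only for Theorem \ref{thm:rigid}. We quote the following result. Part (a) combines the curvature criterion for $L^2$ boundedness \cite{To99} with the weak type estimate of \cite{NTV}, applied to $\sigma/A$. Part (b) combines the same estimate with \cite{CMM}. See also \cite[Chapters 2 and 3]{To14}.

\begin{thm}\label{thm:weak}
Let $\sigma$ be a positive measure, let $\nu$ be a finite complex measure on $\C$, and let $t>0$.
\begin{enumerate}[label=(\alph*),leftmargin=0.9cm]
\item If for every disc $D$, of radius $r$, we have $\sigma(D)\le Ar$ and $\iiint_{D^3}\cu^2\,d\sigma\,d\sigma\,d\sigma\le A^2\sigma(D)$, then $\sigma(\{\Ca_*\nu>t\})\lesssim A\|\nu\|/t$.
\item If $\sigma$ is length on the graph of a $2$-Lipschitz function, then $\sigma(\{\Ca_*\nu>t\})\lesssim\|\nu\|/t$.
\end{enumerate}
\end{thm}

Let $\mu$ be a finite positive measure. Call a point $z$ \underline{$\tau$-light} if $\mu(\{|w-z|\le r\})\le\tau r$ for all $r>0$. By the Vitali covering lemma,
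\begin{equation}\label{eq:light}
\text{the points which are not $\tau$-light have a shadow of outer measure }\lesssim\|\mu\|/\tau .
\end{equation}

\begin{lem}\label{lem:onezero}
Let $R$ be a square, let $\mu$ be a finite positive measure with compact support, and let $u=h+U^\mu$, where $h\in C^1(R)$ and $|\nabla h-(0,1)|\le\frac1{10}$. For all $x$ outside a set of measure $O(\|\mu\|)$, the restriction of $u$ to $R\cap\{\Re\zeta=x\}$ is continuous and has at most one zero. The same holds with $(0,-1)$ in place of $(0,1)$.
\end{lem}
\begin{proof}
Let $\tau$ be a small absolute constant. By \eqref{eq:light} we may discard the lines which contain a point that is not $\tau$-light. If $z,z'$ are $\tau$-light and $s=|z-z'|$, then
\begin{equation}\label{eq:Taylor}
U^\mu(z')-U^\mu(z)=\Re\big((z'-z)\,\Ca_s\mu(z)\big)+O(\tau s).
\end{equation}
Indeed, for $|w-z|>2s$ we have $\log|z'-w|-\log|z-w|=\Re\frac{z'-z}{z-w}+O(s^2|z-w|^{-2})$, and the error integrates to $O(\tau s)$. The integrals of $|\log(|z-w|/s)|$ and $|\log(|z'-w|/s)|$ over $|w-z|\le2s$ are $O(\tau s)$, and $\Ca_{2s}\mu(z)=\Ca_s\mu(z)+O(\tau)$.

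Since $s\,\Ca_s\mu(z)\to0$ as $s\to0$ at a light point, \eqref{eq:Taylor} gives the continuity. For $\tau$ small it also shows that any two light zeros $z,z'$ of $u$ in $R$ satisfy
\begin{equation}\label{eq:cone}
|\Im(z'-z)|\le\Big(\frac15+|\Ca_s\mu(z)|\Big)s,\qquad s=|z-z'| .
\end{equation}
Let $Z$ be the set of light zeros $z\in R$ for which $|\Ca_s\mu(z)|\ge\frac14$ for some $s$, and let $r(z)\le4\|\mu\|$ be the supremum of these $s$. By \eqref{eq:cone}, two light zeros on one vertical line both belong to $Z$. It remains to estimate the shadow of $Z$.

By the Vitali lemma there are $z_j\in Z$, with $r_j=r(z_j)$, such that the intervals $[\Re z_j-2r_j,\Re z_j+2r_j]$ are disjoint and the shadow of $Z$ has outer measure at most $20\sum r_j$. For $j\ne k$ we have $|z_j-z_k|>r_j$, so \eqref{eq:cone} gives $|\Im(z_j-z_k)|\le\frac12|z_j-z_k|$. It follows that the horizontal segments $[z_j-r_j,z_j+r_j]$ all lie on the graph of one $2$-Lipschitz function.

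Choose $s\in(r_j/2,r_j]$ with $|\Ca_s\mu(z_j)|\ge\frac14$. As $z_j$ is light, $\Ca_{4s}\mu(z)=\Ca_s\mu(z_j)+O(\tau)$ for $|z-z_j|\le r_j$. Thus $\Ca_*\mu>\frac18$ on all the segments, and Theorem \ref{thm:weak}(b) gives $\sum r_j\lesssim\|\mu\|$.
\end{proof}

\begin{rmk}
Eremenko \cite[Problem 2]{Er08} asked the following. If subharmonic functions $u_k$ converge uniformly to $x$ on $(-1,1)^2$, can the components of $\{u_k<0\}$ other than the one containing $-\frac12$ meet every horizontal segment? For large $k$ they cannot. On $\frac12S$ we have $u_k=h_k+U^{\mu_k}$ with $\|\mu_k\|\to0$ and $\nabla h_k\to(1,0)$. By Lemma \ref{lem:onezero}, with the axes exchanged, most segments with $|y|<\frac12$ meet $\{u_k<0\}$ in a single interval, and this interval lies in the main component.
\end{rmk}

\section{Construction of a special function}
The weight in the proof of Theorem \ref{thm:exist} will be close to $\Re(e^{q\zeta}F(\zeta))$. Its Riesz mass is governed by $\db F$, and windows can be opened where $F$ vanishes. The following lemma provides $F$. It is the only result of this section that is used later.

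\begin{lem}\label{lem:special}
There is an absolute constant $C_1\ge1$ such that for every $L\ge1$ there are a smooth function $F:\C\to\C$, an integer $n$, and points $p_m$, $m\in\Z$, with the following properties. Here $\ell=1/n$ and $\Lambda=e^{C_1L^2}$.
\begin{enumerate}[label=($F_\arabic*$),leftmargin=1.2cm]
\item $F(\zeta+1)=F(\zeta)$, and $F=1$ for $|y|\ge1$.
\item $\col{\db F}\lesssim1/L$.
\item $\ell\ge1/\Lambda$, and the derivatives of $F$ of orders $1$, $2$, $3$ are at most $\Lambda$.
\item $\Re p_m=m\ell$ and $p_{m+n}=p_m+1$. The squares $P_m=p_m+[-40\ell,40\ell]^2$ are disjoint, they lie in $\{|y|<1\}$, and $F=0$ on each of them.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\theta=3/4$, and let $J$ be the least integer with $\theta^J\le1/L$. We construct $1$-periodic functions $F_0,\dots,F_J$ and numbers $\rho_j\in(0,1]$ such that:
\begin{enumerate}[label=(\alph*),leftmargin=0.9cm]
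\item $|\nabla^kF_j|\le\rho_j^{-k}$ for $k=1,2,3$.
\item Every vertical line contains a point where $|F_j|\le\theta^j$ and $|y|\le\frac1{100}\sum_{i<j}\theta^i$.
\end{enumerate}
We begin with $F_0=1$ and $\rho_0=1$.

\underline{Choosing the squares.} Given $F_j$, put $n_j=\lceil10^7\theta^{-j}\rho_j^{-1}\rceil$ and $\ell_j=1/n_j$. For each $m$ take a point $w_m$ as in (b) on the line $x=m\ell_j$, periodically in $m$. We choose $p_m$ among the $401$ points $w_m+200is\ell_j$, $0\le s\le400$, again periodically, so that the squares
$$
R_m=p_m+[-50\ell_j,50\ell_j]^2
$$
are disjoint. This can be done one square at a time: only $200$ other squares have shadows meeting that of $R_m$, and each of them excludes at most two candidates. Every point of $R_m$ is within $10^5\ell_j\le\theta^j\rho_j/100$ of $w_m$. By (a),
\begin{equation}\label{eq:flat}
|F_j-F_j(w_m)|\le\theta^j/100\quad\text{on }R_m .
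\end{equation}

\underline{The inductive step.} For $j<J$ put $L_j=L\theta^{j/2}\ge1$ and
$$
F_{j+1}(\zeta)=F_j(\zeta)+\sum_mF_j(w_m)\,\psi_{L_j}\Big(\frac{\zeta-p_m}{\ell_j}\Big).
$$
By $(P_3)$ and \eqref{eq:flat}, every vertical line over $[m\ell_j,(m+1)\ell_j]$ contains a point of $R_m$ where $|F_{j+1}|\le(\frac1{\sqrt2}+\frac1{100})\theta^j\le\theta^{j+1}$. This gives (b). By $(P_2)$, property (a) holds with $\rho_{j+1}=\frac12\ell_je^{-CL_j^2}$.

A vertical line meets at most $101$ of the squares, and $\col{\db\psi}$ does not change when the variable is rescaled. Hence
$$
\col{\db F_{j+1}}\le\col{\db F_j}+C\theta^j/L_j=\col{\db F_j}+C\theta^{j/2}/L .
$$
Summing over $j$, and using $J\lesssim\log(2L)$, we get
$$
\col{\db F_J}\lesssim\frac1L,\qquad\log\frac1{\rho_J}\lesssim\sum_{j<J}(L^2\theta^j+j+1)\lesssim L^2 .
$$

\underline{The last step.} Choose the squares $R_m$ for $j=J$, and put $n=n_J$. By \eqref{eq:flat}, $|F_J|\le2/L$ on these squares. Let $\chi:\C\to[0,1]$ be a fixed smooth function, equal to $1$ on $[-40,40]^2$ and supported in $[-50,50]^2$. Define
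$$
F(\zeta)=F_J(\zeta)\Big(1-\sum_m\chi\Big(\frac{\zeta-p_m}\ell\Big)\Big).
$$
This increases $\col{\db F_J}$ by $O(1/L)$, and the derivatives of $F$ of orders $1$, $2$, $3$ are $O(\ell^{-3})$. Also $\log(1/\ell)\lesssim L^2$. All the squares used in the construction lie in $\{|y|\le\frac1{25}\}$. Properties $(F_1)$--$(F_4)$ follow.
\end{proof}

\section{The Proof of Theorem \ref{thm:exist}}
Let $q$ be a large integer. Apply Lemma \ref{lem:special} with
$$
L=\sqrt{\frac{\log q}{5C_1}},\qquad\text{so that}\qquad L\le\Lambda=q^{1/5},
$$
and put $b=1/(qL)$. Let $\chi_1:\C\to[0,1]$ be a smooth $1$-periodic function which equals $1$ on the squares $\frac14P_m$, vanishes outside the squares $\frac12P_m$, and satisfies $|\nabla^k\chi_1|\lesssim\ell^{-k}$ for $k=1,2$. For $|y|\le\pi$ define
$$
\Phi=F+10b\chi_1,\qquad H=\big(|\db F|^2+L^{-2}\big)^{1/2},\qquad u_0=\Re\big(e^{q\zeta}\Phi\big)+\frac5q\,e^{qx}H .
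$$
Since $q$ is an integer, $(F_1)$ shows that $u_0$ extends smoothly to $\C$ with period $2\pi i$. Moreover $u_0(\zeta+1)=e^qu_0(\zeta)$.

\subsection{The function $u_0$ is subharmonic and has a small mean}
We have
$$
\Delta(e^{q\zeta}\Phi)=e^{q\zeta}(4q\,\db\Phi+\Delta\Phi),\qquad\Delta(e^{qx}H)=e^{qx}(q^2H+2qH_x+\Delta H).
$$
By $(F_3)$, the first and second derivatives of $\Phi$, $\chi_1$ and $H$ are $O(\Lambda^3)$. Since $H\ge|\db F|$ and $H\ge1/L$,
$$
e^{-qx}\Delta u_0\ge5qH-4q|\db F|-O(\Lambda^3)\ge\frac qL-O(\Lambda^3)>0 .
$$
Two integrations by parts give $|\mean{e^{iqy}\Phi}|\lesssim q^{-2}\Lambda^3\le b$, and $(F_2)$ gives $\mean H\lesssim1/L$. Therefore
\begin{equation}\label{eq:mean0}
\mean{u_0}(x)\lesssim b\,e^{qx}\qquad\text{for every }x .
\end{equation}

\subsection{The weight has infinitely many families of islands}
On $P_m$ we have $F=0$ and $H=1/L$, so
$$
u_0=b\,e^{qx}(5+10\chi_1\cos qy).
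$$
Thus $u_0=5be^{qx}$ on $P_m\setminus\frac12P_m$. On $\frac14P_m$ we have $u_0<0$ wherever $\cos qy<-\frac12$. As $q\ell\ge q^{4/5}$, this happens on a horizontal band which crosses $\frac14P_m$.

In this band choose finitely many small squares $Q$ such that the $4Q$ are disjoint and lie in the band, and the shadows of the $Q$ cover $[m\ell,(m+1)\ell]$. Five staggered rows of equal squares will do. Let $v_m$ be the function given by $(W_1)$ for these squares and $P=P_m$. On $P_m$ replace $u_0$ by
$$
\max\{u_0,\ t_mv_m\},\qquad t_m=b\min_{P_m}e^{qx}.
$$
Nothing changes on $P_m\setminus\frac12P_m$, so the new function is subharmonic. Since $u_0<0$ on the band, each $Q$ is a window of the new function, of some height at most $t_m$. Insert the function $V$ of Lemma \ref{lem:nested} into each of these windows. We make all choices periodically in $m$, with the heights multiplied by $e^q$ from one period to the next, and we repeat the changes with period $2\pi i$.

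Call the result $u$. It satisfies the hypotheses of Lemma \ref{lem:glue}, the $k$-th family of islands being $\{T_Q^{-1}I\}$, where $Q$ runs over the windows and $I$ over the $k$-th family of Lemma \ref{lem:nested}. The set $E$ of Lemma \ref{lem:glue} lies in $\bigcup\frac14P_m$.

Let $P=\bigcup P_m$. In the strip $|y|\le\pi$ we have $u=u_0$ outside $P$, and $|u|\le15be^{qx}$ on $P$. Also $u\ge e^{qx}\cos qy$ for $1\le|y|\le\pi$. Together with \eqref{eq:mean0} this gives
\begin{equation}\label{eq:mean}
\mean{u^+}\gtrsim e^{qx},\qquad\mean{u^-\mathbf 1_{\C\setminus P}}=\mean{u^+}-\mean u-\mean{u^-\mathbf 1_P}\ge\mean{u^+}-Cbe^{qx}.
\end{equation}

\subsection{The entire function has the required deficiencies}
Let $f$ be given by Lemma \ref{lem:glue} for $u$ and $(a_k)$, and write $r=e^x$. By $(E_1)$, $(E_2)$ and \eqref{eq:mean},
$$
T(r,f)\le\mean{u^+}(x)+o(r^q),\qquad m(r,0)\ge\mean{u^+}(x)-Cb\,r^q-o(r^q).
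$$
By $(E_3)$ for two different values of $k$, the function $f$ is not constant. The first fundamental theorem gives $T(r,f)\ge m(r,0)-O_f(1)$. So for large $r$ the ratio $T(r,f)/r^q$ lies between two positive constants, and $f$ has order and lower order $q$. Now $(E_3)$ gives $\delta(a_k,f)>0$ for every $k$. Finally, by the first inequality in \eqref{eq:mean},
$$
1-\delta(0,f)\lesssim b\lesssim\frac1{q\sqrt{\log q}} .
$$
This proves Theorem \ref{thm:exist}.\qed

\section{The Proof of Theorem \ref{thm:rigid}}
Let $\tau>0$ be a small number, depending only on $\eps$. We take $c(\eps)$ small in terms of $\tau$. Choose $\kappa$ with
$$
2-\Sigma(f)<\kappa<\frac{c(\eps)}{q\sqrt{\log(q+1)}},\qquad\text{and put}\qquad\eta=q\kappa .
$$
In particular $\eta/\tau$ is as small as we wish. Let $\mathcal A$ be any finite set of finite deficient values with $\sum_{a\in\mathcal A}\delta(a,f)>1-\kappa$. Let $d\in(0,1]$ be a lower bound for the distances between its points, and put
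$$
g(z)=\frac{20}d\,zf'(z).
$$
We shall find arbitrarily large circles on which the set $\{|g|<1\}$ consists of exactly $q$ arcs. Each arc can serve only one deficient value.

\subsection{The rescaled functions have a limit with small Riesz mass}
Write $T(r)=T(r,f)$. We use P\'olya peaks of order $\lambda$ \cite{DS}: there are $r_k\to\infty$ and $\epsilon_k\to0$ such that
$$
T(tr_k)\le(1+\epsilon_k)\,t^\lambda\,T(r_k)\qquad\text{for }\epsilon_k\le t\le1/\epsilon_k .
$$
Put $T_k=T(r_k)$. Below, $o(\cdot)$ refers to $k\to\infty$, with $r/r_k$ in a compact subset of $(0,\infty)$, and may depend on $f$ and $\mathcal A$.

The lemma on the logarithmic derivative bounds $m(r,f'/(f-a))$ by a multiple of $\log r+\log T(2r)$, which is $o(T_k)$. The standard inequalities \cite[Chapter 2]{Ha} therefore give
\begin{equation}\label{eq:Nev}
m(r,g)\le T(r)+o(T_k),\qquad m(r,1/g)\ge\sum_{a\in\mathcal A}m(r,a)-o(T_k)\ge(1-\kappa)T(r)-o(T_k).
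\end{equation}
By Jensen's formula, $m(r,g)-m(r,1/g)$ is bounded below for $r\ge1$.

The functions $u_k(\zeta)=T_k^{-1}\log|g(r_ke^\zeta)|$ are subharmonic on the cylinder $\C/2\pi i\Z$, and they are locally bounded in $L^1$. Passing to a subsequence, we may assume that they converge in $L^1_{\mathrm{loc}}$ to a subharmonic function $u$. The means $\mean{u_k}$ and $\mean{u_k^+}$ are convex in $x$, so they converge at every point. Hence
\begin{equation}\label{eq:limit}
0\le\mean u(x)\le\kappa e^{\lambda x},\qquad\mean{u^+}(x)\le e^{\lambda x},\qquad\mean{u^+}(0)\ge1-\kappa .
\end{equation}
In particular $\mean{|u|}\le2e^{\lambda x}$. Let $\mu=\Delta u/2\pi$, a measure on the cylinder. Then $\mu(\{\Re\zeta\le x\})$ is the right derivative of $\mean u$ at $x$, so
\begin{equation}\label{eq:mass}
\mu(\{\Re\zeta\le x\})\le q\,\mean u(x+1/q)\lesssim\eta\,e^{\lambda x}.
\end{equation}

\subsection{Near one circle the limit is close to a harmonic function}
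Put
$$
W=u*\varphi_{1/q},\qquad G=\frac2q\,e^{-q\zeta}\,\partial W,\qquad\gamma=\db G=\frac1{2q}\,e^{-q\zeta}\Delta W .
$$
Since $|\lambda-q|\le\frac12$, the bounds \eqref{eq:limit} and \eqref{eq:mass} give
\begin{equation}\label{eq:gamma}
\mean{|G|}\lesssim e^{|x|/2},\qquad\mean{|\gamma|}\lesssim\eta e^{|x|/2},\qquad|\nabla\gamma|\lesssim q^2\eta e^{|x|/2}.
\end{equation}

The kernel $K(\zeta)=\frac1{2\pi}\coth\frac\zeta2$ is a fundamental solution of $\db$ on the cylinder. It differs from $\pm\frac1{2\pi}$ by $O(e^{-|x|})$ as $x\to\pm\infty$. Consider the integral over the cylinder
$$
G_0(\zeta)=\int\Big(K(\zeta-w)+\frac{\operatorname{sign}\Re w}{2\pi}\Big)\gamma(w)\,dA(w).
$$
Write $s=\Re w$. The mean over $y$ of the modulus of this kernel is at most a constant times $(1+\log^+\frac1{|x-s|})e^{-|x-s|}$, plus a constant when $s$ lies between $0$ and $x$. Hence the integral converges and $\mean{|G_0|}\lesssim\eta e^{|x|/2}$. The function $G-G_0$ is holomorphic on the cylinder, and its mean modulus is $O(e^{|x|/2})$. All its non-constant Fourier coefficients therefore vanish, and $G=\beta+G_0$ for some $\beta\in\C$.

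We claim that
\begin{equation}\label{eq:Lip}
|\nabla G|\lesssim q\eta\,e^{|x|/2}.
\end{equation}
Split $K$ by a smooth cut-off at distance $1/q$ from its pole. In the near part let the derivative fall on $\gamma$, and use the last bound in \eqref{eq:gamma}. In the far part let it fall on the kernel, whose gradient is $O((1/q+|x-s|)^{-2})$ for $|x-s|\le1$ and $O(e^{-|x-s|})$ otherwise. Then use the middle bound in \eqref{eq:gamma}. Both parts are $O(q\eta e^{|x|/2})$.

Now $W_x=q\Re(e^{q\zeta}G)$, and $W\to0$ as $x\to-\infty$. So for $|x|\le20$, by \eqref{eq:Lip},
\begin{equation}\label{eq:W}
W(\zeta)=\int_0^\infty q\Re\big(e^{q(\zeta-s)}G(\zeta-s)\big)\,ds=\Re\big(e^{q\zeta}G(\zeta)\big)+O(\eta e^{qx}).
\end{equation}
As $u\le W$, taking means at $x=0$ gives $1-\kappa\le|\beta|+O(\eta)$. Thus $|\beta|\ge\frac12$.

\underline{Claim:} There is $x_0\in[0,1)$ such that $|G(x_0+iy)-\beta|\le\tau$ for all $y$.

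\underline{Proof of the claim:} Let $\nu$ be the measure $\pi^{-1}\gamma\,dA$ on the plane, restricted to the rectangle $|x|\le3$, $|y|\le2\pi$. Then $\|\nu\|\lesssim\eta$. Since $K(\zeta)-1/(\pi\zeta)$ is bounded for $|y|\le\pi$, we have
$$
G=\beta+\Ca\nu+O(\eta)\qquad\text{for }|x|\le2,\ |y|\le\pi .
$$
Suppose that the claim fails. For each even $j$, $0\le j<q$, choose $\zeta_j$ with $\Re\zeta_j=j/q$, $|\Im\zeta_j|\le\pi$ and $|G(\zeta_j)-\beta|>\tau$. By \eqref{eq:Lip}, $\Ca_*\nu\ge|\Ca\nu|>\tau/2$ on the horizontal segment $[\zeta_j,\zeta_j+1/q]$. Let $\sigma$ be length on the union of these segments. Then $\frac12\le\|\sigma\|\le1$, and a disc of radius $r$ has mass at most $2r$.

Three points of the support whose mutual distances are less than $1/q$ lie on one segment, so their curvature is $0$. In general $\cu\le2/|z-w|$, where $[z,w]$ is the longest side of the triangle. The third vertex then lies within $|z-w|$ of $z$. Hence for every disc $D$
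$$
\iiint_{D^3}\cu^2\,d\sigma\,d\sigma\,d\sigma\lesssim\int_D\int_{|z-w|\ge1/q}\frac{d\sigma(w)}{|z-w|}\,d\sigma(z)\lesssim\sigma(D)\log(q+1).
$$
Theorem \ref{thm:weak}(a) gives $\frac12\lesssim\eta\sqrt{\log(q+1)}/\tau\le c(\eps)/\tau$. This is false when $c(\eps)$ is small, and the claim is proved.

\medskip
By the claim, \eqref{eq:Lip} and \eqref{eq:W},
\begin{equation}\label{eq:close}
W(\zeta)=\Re(\beta e^{q\zeta})+O(\tau e^{qx_0})\qquad\text{for }|x-x_0|\le5/q .
\end{equation}

\subsection{On some circle the set $\{|g|<1\}$ consists of $q$ arcs}
Rescale by setting
$$
\tilde u_k(\zeta)=\frac1{|\beta|e^{qx_0}}\;u_k\Big(x_0+\frac{\zeta-i\arg\beta}q\Big).
$$
This function has period $2\pi qi$. The mollifications of $u_k$ converge locally uniformly, and the Riesz measures converge weakly. So for large $k$, by \eqref{eq:close} and \eqref{eq:mass}:
\begin{itemize}
\item $\tilde u_k*\varphi_1=e^x\cos y+O(\tau)$ for $|x|\le5$;
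\item the Riesz mass of $\tilde u_k$ in one period of the strip $|x|\le5$ is $O(\eta)$.
\end{itemize}
Put $\xi_j=i\pi(j+\frac12)$ for $0\le j<2q$. Let $\mu_j$ be the Riesz measure of $\tilde u_k$ restricted to the disc $|\zeta-\xi_j|<5$. These discs have bounded overlap, so $\sum_j\|\mu_j\|\lesssim\eta$. In the $j$-th disc write $\tilde u_k=h_j+U^{\mu_j}$ with $h_j$ harmonic. For $|\zeta-\xi_j|<4$ we have
$$
h_j=h_j*\varphi_1=\tilde u_k*\varphi_1-U^{\mu_j}*\varphi_1=e^x\cos y+O(\tau).
$$
Both $h_j$ and $e^x\cos y$ are harmonic, so their gradients differ by $O(\tau)$ for $|\zeta-\xi_j|<3$. Hence on the square $R_j=\xi_j+[-\frac1{30},\frac1{30}]^2$ the gradient of $h_j$ is within $\frac1{10}$ of $(0,1)$ or of $(0,-1)$.

Apply Lemma \ref{lem:onezero} and \eqref{eq:light} to every $j$. The exceptional sets have total measure $O(\eta/\tau)<\frac1{30}$. So there is $x\in[0,\frac1{30}]$, depending on $k$, such that for every $j$ the vertical line over $x$ contains at most one zero of $\tilde u_k$ in $R_j$, and all its points are $\tau$-light for $\mu_j$.

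Lightness and the bound $\|\mu_j\|\lesssim\eta$ give $U^{\mu_j}=O(\tau)$ at the points of this line with $|\zeta-\xi_j|<3$. Thus
$$
\tilde u_k(x+iy)=e^x\cos y+O(\tau)\qquad\text{for all }y .
$$
For $\tau$ small it follows that, in one period of this line, $\tilde u_k$ changes sign in each $R_j$ and has no zeros outside these squares. So its negative set consists of exactly $q$ intervals, and the integral of $|\tilde u_k|$ over each of them is $2e^x+O(\tau)$.

We return to $g$ and put $r=r_ke^{x_0+x/q}\in[r_k,e^2r_k]$. The set $\{|g|<1\}$ meets the circle $|z|=r$ in exactly $q$ arcs $J_1,\dots,J_q$. The numbers
$$
m_j=\frac1{2\pi}\int_{J_j}\log\frac1{|g(re^{i\theta})|}\,d\theta
$$
are equal to each other up to factors $1+O(\tau)$, and their sum is $m(r,1/g)$. By \eqref{eq:Nev} and Jensen's formula, and since $T(r)\ge T_k$,
\begin{equation}\label{eq:arcs}
1-\kappa-o(1)\le\frac1{T(r)}\sum_jm_j\le1+o(1),\qquad\frac{m_j}{T(r)}=\frac{1+O(\tau)}q
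\end{equation}
for large $k$.

\subsection{There are no small deficiencies}
On each arc $|zf'|<d/20$, so $f$ varies there by less than $2\pi d/20<d/3$. Say that an arc belongs to $a\in\mathcal A$ if $|f-a|<d/3$ somewhere on it. An arc belongs to at most one value. Let $p(a)$ be the number of arcs which belong to $a$, and let $M(a)$ be the sum of $m_j$ over these arcs.

On the arcs which do not belong to $a$ we have $|f-a|\ge d/3$. On the rest of the circle we use
$$
\log^+\frac1{|f-a|}\le\log^+\frac1{|g|}+\log^+\Big|\frac g{f-a}\Big| .
$$
The first term on the right vanishes outside the arcs, and the mean of the second is $o(T_k)$. Hence
\begin{equation}\label{eq:own}
\delta(a,f)\le\frac{m(r,a)}{T(r)}+o(1)\le\frac{M(a)}{T(r)}+o(1).
\end{equation}
Since $\delta(a,f)>0$, we get $p(a)\ge1$ for large $k$. So $\mathcal A$ has at most $q$ elements. Any further finite deficient value could have been included in $\mathcal A$. Therefore $f$ has at most $q$ finite deficient values, and we may take $\mathcal A$ to be the set of all of them.

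If some arc belonged to no value, then \eqref{eq:arcs} and \eqref{eq:own} would give $1-\kappa\le1-(1-O(\tau))/q+o(1)$. This is impossible because $q\kappa=\eta$ is small. So $\sum_ap(a)=q$.

Finally, apply \eqref{eq:own} to the values other than $a$ and use \eqref{eq:arcs}:
$$
\frac{M(a)}{T(r)}\le1-\sum_{a'\ne a}\delta(a',f)+o(1)\le\delta(a,f)+\kappa+o(1).
$$
Together with \eqref{eq:own}, \eqref{eq:arcs} and $\kappa\le\tau/q$, this shows that for large $k$
$$
\delta(a,f)=\frac{p(a)}q\,\big(1+O(\tau)\big).
$$
The implied constant is absolute, so a suitable choice of $\tau$ completes the proof of Theorem \ref{thm:rigid}.\qed

\end{document}
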